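\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{booktabs}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\avgcost}{\overline{cost}}
\DeclareMathOperator{\avgopt}{\overline{opt}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator*{\EX}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}

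\title{Random pivots: Near-linear time approximation schemes\\ for median trees and rankings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Uniform sampling reduces $1$-median in any submetric of $\ell_1$ to an instance with very few points.
When the points are rankings or evolutionary trees, the small instance still has to be solved, and this is where the difficulty lies.
We show that sampling handles this step too.
Our main result is a $(1+\epsilon)$-approximation, in time $2^{\poly(1/\epsilon)}\, n\polylog n$, for fitting a binary tree with $n$ leaves to a complete system of quartet preferences.
It applies in particular to Minimum Quartet Inconsistency, for which the best known ratio was $O(n^2)$ and a constant ratio has been sought since 2000.
Combined with stable coresets, it gives the first approximation schemes for the median tree under the quartet and triplet distances, where the best known ratio was $2$.
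It also gives near-linear time approximation schemes for the Kendall-tau median and for feedback arc set in tournaments.
All our median algorithms read only $O(\epsilon^{-2}\log n)$ uniformly sampled inputs.
\end{abstract}

\section{Introduction}

Many tasks in data analysis ask to merge conflicting descriptions of the same $n$ items into a single one. The usual formalization is the $1$-median problem, which seeks a point of a metric space with the smallest average distance to the inputs. For rankings under the Kendall-tau distance, this is Kemeny's voting rule. For evolutionary trees under the quartet distance, it is the objective of ASTRAL~\cite{Astral14}, a standard method for inferring a species tree from gene trees.

Such an instance can be large in two ways: it can have many inputs, and each input can involve many items. The first is now well understood. Carmel and Krauthgamer~\cite{CK25} introduced \emph{stable coresets}, which preserve the comparison between every two candidate centers, and proved that $O(\epsilon^{-2}\log d)$ uniform samples form one in $\ell_1^d$. Their guarantee passes to submetrics, and thus covers both rankings and trees.

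A coreset does nothing about the number of items. The Kendall-tau median is NP-hard already for four rankings~\cite{DKNS01}, and its approximation scheme~\cite{KS07} examines all pairs of items. The cost of that scheme leads~\cite{CK25} to consider heuristics and constant-factor algorithms instead. Much less is known for trees. The quartet median is NP-hard, and the best known ratio is the factor $2$ obtained by returning an input tree~\cite{LS19}. If the quartet preferences need not come from trees, we get Minimum Quartet Inconsistency, where the best known ratio is $O(n^2)$. Whether a constant is possible is a question of Jiang, Kearney and Li~\cite{JKL00}, see also~\cite{GN03}. Can these problems be solved almost optimally, and can this be done in about the time needed to write down the answer?

We answer both questions affirmatively. A single algorithm, which samples the items as well as the inputs, achieves ratio $1+\epsilon$ for all these problems in time near-linear in $n$.

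\subsection{Problem setup and definitions}\label{sec:setup}

In $1$-median, we are given a finite multiset $P$ in a metric space $(\mathcal X,\dist)$, and seek $x\in\mathcal X$ that minimizes
\[
  \avgcost(x,P):=\frac1{|P|}\sum_{p\in P}\dist(x,p).
\]
We denote the minimum by $\avgopt(P)$.

Let $V$ be a set of $n$ items. Unless stated otherwise, a \emph{tree} is unrooted, its leaves are the items, and its internal nodes have degree $3$. A \emph{quartet} is a set of four items. A tree $T$ induces on each quartet $q=\{u,v,x,y\}$ one of the three \emph{topologies} $uv|xy$, $ux|vy$, $uy|vx$, namely the pairing whose two paths in $T$ are disjoint. We denote it by $T|_q$. Similarly, a rooted binary tree induces one of three topologies on each set of three items.

\begin{definition}[The four metrics]\label{def:metrics}
The \emph{Kendall-tau} distance between two rankings is the number of pairs that they order differently. The \emph{Kemeny--Snell} distance extends it to rankings with ties, charging $1/2$ for a pair that is tied in exactly one of the two. The \emph{triplet} distance between two rooted binary trees, and the \emph{quartet} distance between two trees, count the sets of three, respectively four, items on which the topologies differ.
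\end{definition}

All four metrics embed isometrically in $\ell_1^{O(n^4)}$. We treat them through one optimization problem.

\begin{definition}[Quartet instance]
A \emph{quartet instance} $I$ consists of items $V$ with positive integer weights $w_v$, and a cost $c_q(\tau)\in[0,1]$ for every quartet $q$ and every topology $\tau$ of $q$, such that
\begin{equation}\label{eq:sep}
  \forall q,\ \forall \tau\ne\tau',\qquad c_q(\tau)+c_q(\tau')\ge \tfrac12 .
\end{equation}
Writing $\mu(q):=\prod_{v\in q}w_v$, the goal is to find a tree $T$ that minimizes
\[
  \cost(T):=\sum_q \mu(q)\, c_q(T|_q).
\]
The minimum is denoted by $\opt(I)$, or simply $\opt$.
\end{definition}

Algorithms access the costs through queries. \emph{Minimum Quartet Inconsistency} is the special case with unit weights where each quartet has one topology of cost $0$ and two of cost $1$. Condition~\eqref{eq:sep} says that no quartet is missing from the data. It cannot be dropped, since deciding whether some tree satisfies a partial list of quartet topologies is NP-complete~\cite{Steel92}.

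\subsection{Our contribution}

Our main theorem is an approximation scheme for every quartet instance. Its proof has two parts: a framework for splitting an instance at a small loss (Section~\ref{sec:framework}), and a recursive algorithm that implements it by sampling (Section~\ref{sec:scheme}).

\begin{restatable}{theorem}{mainthm}\label{thm:main}
There is a randomized algorithm that, given $\epsilon\in(0,1)$ and a quartet instance with $n$ items, total weight $W$, and costs that are integer multiples of $1/D$, runs in time $2^{\poly(1/\epsilon)}\, n\polylog(DW)$ and, with probability at least $9/10$, returns a tree of cost at most $(1+\epsilon)\opt$.
\end{restatable}

For Minimum Quartet Inconsistency, this improves the ratio from $O(n^2)$ to $1+\epsilon$, while reading only $n\polylog n$ of the $\binom n4$ input entries for fixed $\epsilon$. The dependence on $n$ is optimal up to logarithmic factors. The dependence on $1/\epsilon$ cannot be polynomial unless $\mathrm{NP}\subseteq\mathrm{BPP}$, because the problem is NP-hard~\cite{BJKLW99} and its objective is an integer below $n^4$.

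The weights let one theorem cover all four metrics. One very heavy item acts as a root, and two very heavy items act as the two ends of a ranking. Sampling the inputs as in~\cite{CK25} then gives the following (Section~\ref{sec:applications}).

\begin{restatable}{theorem}{medianthm}\label{thm:median}
Consider any of the four metrics of Definition~\ref{def:metrics}, and let $\epsilon\in(0,1)$. There is an algorithm that reads $O(\epsilon^{-2}\log n)$ uniform samples from $P$, runs in time $2^{\poly(1/\epsilon)}\,n\polylog n$, and with probability at least $4/5$ returns a $(1+\epsilon)$-approximate $1$-median of $P$.
\end{restatable}

Table~\ref{tab:results} compares these results with earlier ones. We also obtain approximation schemes for $k$-median in the same metrics. The results are theoretical; the constants are large and we have not optimized them.

\begin{table}[t]
\centering\small
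\caption{The best previous guarantees known to us. For each of these problems we obtain ratio $1+\epsilon$ in time $2^{\poly(1/\epsilon)}n\polylog n$.}
\label{tab:results}
\begin{tabular}{ll}
\toprule
\textbf{Problem} & \textbf{Previous guarantee}\\
\midrule
Minimum Quartet Inconsistency & ratio $O(n^2)$~\cite{JKL98}\\
Rooted triplet inconsistency, complete input & ratio $O(n)$~\cite{BGJ10}\\
Median tree, quartet or triplet distance & ratio $2$~\cite{BDF11,LS19}\\
Kendall-tau median, feedback arc set in tournaments & $1+\epsilon$ in time $\Omega(n^2)$~\cite{KS07}\\
 & constant ratio in near-linear time~\cite{ACN08,CDN26}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Technical overview}

We follow the plan that Kenyon-Mathieu and Schudy~\cite{KS07} devised for tournaments. Start from a solution that no single-item move improves. If its cost is a constant fraction of the maximum possible, an additive approximation suffices. Otherwise split the solution at a random place and recurse. Their analysis rests on comparing the position of an item in the current ranking with its position in an optimal one. Two trees have no common system of positions, and their parts can have very different influence on the cost. We address this as follows.

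We split a tree at the node where the paths between three random items meet, and call these items the \emph{pivot}. Each of the three branches becomes a new instance, in which everything outside the branch is merged into one heavy item. An exchange argument on seven items shows that, for all weights and all tree shapes, the split decides a constant fraction of the quartets in expectation.

To compare two trees, we describe a location by its \emph{link}, which records, for every three items, the one that a leaf placed there would be paired with. Links of different trees lie in the same Hamming space. The key observation is that the link of an edge is a fixed coordinatewise function of the links of three leaves. Hence any location in one tree can be copied to the other, with an error controlled by three leaves on which the trees nearly agree. We use this in both directions, to move the items that an optimal tree places in the wrong branch and to invoke local optimality for them. If the current cost is $C$ and the quartets have total weight $E_4$, the split loses only $O(C\sqrt{C/E_4})$ in expectation. Over the entire recursion, these losses form a geometric series.

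Finally, the argument needs local optimality only up to relative precision $1/\polylog n$. At that precision, a polylogarithmic sample of triples reveals the best move of every item, and a polylogarithmic number of batches of moves suffices. This gives the near-linear running time.

\subsection{Related work}

Jiang, Kearney and Li~\cite{JKL98,JKL01} gave an approximation scheme for \emph{maximizing} the number of satisfied quartets. Its error is $\epsilon n^4$, so it says little about the minimization problem when the data is close to a tree. Our base case is a weighted version of their scheme, solved with the staged sampling of Goldreich, Goldwasser and Ron~\cite{GGR98}. Karpinski and Schudy~\cite{KS11} extended~\cite{KS07} to betweenness and other constraints of higher arity, where the solution is still a linear order.

Random pivots were introduced to rank aggregation by Ailon, Charikar and Newman~\cite{ACN08}. Ailon~\cite{Ailon12} sampled the local search of~\cite{KS07} and showed that $n\poly(\log n,1/\epsilon)$ \emph{queries} suffice for a $(1+\epsilon)$-approximation in tournaments. Ailon, Begleiter and Ezra~\cite{ABE14} improved that bound by repeatedly refining a current solution, an idea that we also use. We are not aware of an earlier scheme with near-linear running time. Recently, Carmel, Das and Nguyen~\cite{CDN26} obtained a ratio close to $1.9$ in time $O(n\log n)$, for a weighted generalization of the Kendall-tau median that we do not treat. Not every natural metric on rankings admits a scheme, as the Ulam median is hard to approximate already for four inputs~\cite{Ulam26}.

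The sample size of~\cite{CK25} has since been made independent of the dimension, first in $\ell_2$~\cite{CKP26} and then in $\ell_1$~\cite{CK26}. These works reduce the number of inputs, and do not address solving the reduced instance for rankings or trees.

\section{Preliminaries}\label{sec:prelim}

Fix a quartet instance with at least four items. For $Z\subseteq V$, its \emph{weight} is $w(Z):=\sum_{v\in Z}w_v$ and its \emph{mass} is $\mu(Z):=\prod_{v\in Z}w_v$. Let $E_j:=\sum_{|Z|=j}\mu(Z)$. We call $E_4$ the \emph{volume} of the instance; it bounds the cost of every tree. A \emph{triple} is a set of three items, and a \emph{random triple} equals $t$ with probability $\mu(t)/E_3$.

In a tree $T$, the paths between the items of a triple $t$ meet at one node, the \emph{center} of $t$. This node divides the edges and the leaves of $T$ into three \emph{branches}, each containing one item of $t$.

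\begin{definition}[Link]
The \emph{link} of an edge $e$ of $T$ is the function $\lambda_T(e)$ that maps each triple $t$ to the item of $t$ lying in the same branch as $e$, at the center of $t$. For an item $v$, we write $\lambda_T(v)$ for the link of the edge incident to $v$. The distance $\norm{\lambda-\lambda'}$ between two links, possibly of different trees, is the total mass of the triples on which they differ.
\end{definition}

If $v\in t$ then $\lambda_T(v)(t)=v$. Otherwise, $\lambda_T(v)(t)$ is the item paired with $v$ in the topology $T|_{t\cup\{v\}}$. The cost of giving $v$ the link $\lambda$ is, per unit of weight,
\[
  g_v(\lambda):=\sum_{t\not\ni v}\mu(t)\; c_{t\cup\{v\}}\big(\text{the topology that pairs $v$ with $\lambda(t)$}\big).
\]

\begin{restatable}{fact}{basicfact}\label{fact:basic}
\begin{enumerate}
\item[(a)] The triples that meet a set $Z$ have total mass at most $w(Z)E_2$.
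\item[(b)] $E_2E_4\le E_3^2$.
\item[(c)] $|g_v(\lambda)-g_v(\lambda')|\le\norm{\lambda-\lambda'}$.
\item[(d)] For all trees $T,S$, we have $\sum_v w_v\norm{\lambda_T(v)-\lambda_S(v)}\le 8(\cost(T)+\cost(S))$.
\end{enumerate}
\end{restatable}

Let $X\subseteq V$, and choose an edge $f_v$ of $T$ for each $v\in X$. To \emph{move} $X$ to these edges, attach a new copy of each $v$ at a new node on $f_v$, then delete the old copies and suppress nodes of degree $2$. The effects of the individual moves add up, except for a second-order term.

\begin{restatable}{proposition}{batchprop}\label{prop:batch}
The tree $T'$ obtained by this move satisfies
\[
  \cost(T')\le\cost(T)+\sum_{v\in X}w_v\big[g_v(\lambda_T(f_v))-g_v(\lambda_T(v))\big]+\tfrac32\, w(X)^2E_2 .
\]
The last term can be omitted if $|X|=1$.
\end{restatable}

The next proposition copies a location from one tree to another. Notice that its hypothesis is symmetric in the two trees.

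\begin{restatable}{proposition}{anchorprop}\label{prop:anchor}
Let $T,S$ be trees, let $t$ be a triple, and let $t\subseteq G\subseteq V$. Suppose that every $u\in G$ satisfies $\lambda_T(u)(t)=\lambda_S(u)(t)$ and $\norm{\lambda_T(u)-\lambda_S(u)}\le\theta$. Then for every item $v\notin G$ there is an edge $f$ of $S$ such that
\[
  \lambda_S(f)(t)=\lambda_T(v)(t)
  \qquad\text{and}\qquad
  \norm{\lambda_S(f)-\lambda_T(v)}\le 3\theta+w(V\setminus G)E_2 .
\]
\end{restatable}

\section{A framework for splitting instances}\label{sec:framework}

This section shows that splitting a locally optimal tree at a random pivot makes progress and loses little. The proofs appear in Appendix~\ref{app:framework}.

Let $T$ be a tree for the instance $I$, and let $t$ be a triple. Denote by $V_1,V_2,V_3$ the sets of items in the three branches at the center of $t$. \emph{Splitting} $(I,T)$ at $t$ produces three pairs $(I_j,T_j)$. The instance $I_j$ consists of $V_j$ and a new item $o_j$ of weight $w(V\setminus V_j)$. Quartets inside $V_j$ keep their costs. A topology that involves $o_j$ costs the average of the topologies obtained by substituting for $o_j$ an item $u\notin V_j$, drawn with probability proportional to $w_u$. Averaging preserves~\eqref{eq:sep}, so $I_j$ is a quartet instance, with the same total weight as $I$ and fewer items. The tree $T_j$ is the $j$-th branch, with the center of $t$ turned into the leaf $o_j$. An instance with at most three items has a unique tree, and its cost and volume are $0$.

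Conversely, any trees $S_1,S_2,S_3$ for $I_1,I_2,I_3$ can be \emph{glued} into a tree $S$ for $I$, by identifying the leaves $o_1,o_2,o_3$. The trees obtained in this way are exactly those with a node whose branches contain $V_1,V_2,V_3$. A quartet with at least three items in $V_j$ is accounted for in $I_j$. Every other quartet has the same topology in all glued trees. Denoting by $\kappa\ge0$ the total cost of the latter quartets, we get
\begin{equation}\label{eq:glue}
  \cost(S)=\kappa+\sum_{j=1}^3\cost(S_j).
\end{equation}
The price of committing to the split is therefore
\[
  \loss(t):=\kappa+\sum_{j=1}^3\opt(I_j)-\opt(I).
\]

\begin{restatable}{lemma}{shrinklemma}\label{lem:shrink}
For every tree $T$, splitting at a random triple yields instances whose expected total volume is at most $\frac{34}{35}E_4$.
\end{restatable}

We say that $T$ is \emph{$\eta$-settled} if no item gains much from moving alone, namely,
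\[
  \forall v\in V,\ \forall\text{ edge $e$ of $T$},\qquad g_v(\lambda_T(v))\le g_v(\lambda_T(e))+\eta E_3 .
\]

\begin{restatable}{theorem}{splitthm}\label{thm:split}
Let $T$ be an $\eta$-settled tree of cost $C$. Splitting at a random triple $t$ satisfies
\[
  \EX[\loss(t)]\le \Big(704\sqrt{C/E_4}+16\eta\Big)\, C .
\]
\end{restatable}

\section{An approximation scheme through random pivots}\label{sec:scheme}

We now prove the main theorem. The proofs of the three intermediate results appear in Appendix~\ref{app:scheme}.

\mainthm*

Let $N:=DW\ge n$. In this section and its appendix, $\tilde O(\cdot)$ hides a factor of $2^{\poly(1/\epsilon)}\polylog N$. A random triple, or a quartet with probability proportional to its mass, can be drawn in time $\tilde O(n)$ by tabulating $E_1,\dots,E_4$ for all prefixes of the list of items. In an instance created by splitting, we answer a query by replacing the merged item with a random constituent and querying the parent instance. The answer is a random number in $[0,1]$ whose expectation is the requested cost, and this is all that we need. The recursion will have depth $O(\log N)$, so a query takes time $\tilde O(1)$.

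By an \emph{estimate} we mean an average of independent samples in $[0,1]$, which is required to meet a stated accuracy. The algorithm uses at most $2^{\poly(1/\epsilon)}\poly(N)$ estimates. By Hoeffding's inequality, with $a^{-2}\poly(1/\epsilon)\log N$ samples for accuracy $a$, all of them are accurate with probability at least $39/40$. The next three statements refer to the \emph{idealized run}, in which a batch of estimates containing an inaccurate one is replaced by the exact values. The real run coincides with it with probability at least $39/40$.

We need two subroutines. The first performs local search, and the second solves instances whose cost is comparable to their volume.

\begin{restatable}{lemma}{settlelemma}\label{lem:settle}
Given a tree $T$ and $\eta\in(0,1)$, one can compute an $\eta$-settled tree of cost at most $\cost(T)$ in time $\tilde O(n)\cdot\poly(1/\eta)$.
\end{restatable}

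\begin{restatable}{lemma}{denselemma}\label{lem:dense}
Given $\zeta\in(0,1)$, one can compute a tree of expected cost at most $\opt+\zeta E_4$ in time $\tilde O(n)\cdot 2^{\poly(1/\zeta)}$.
\end{restatable}

Algorithm~\ref{alg:improve} combines them. Its parameters are the same in all recursive calls:
\[
  \alpha:=\frac{\epsilon}{60},\qquad
  \delta:=\Big(\frac{\alpha}{6\cdot10^5}\Big)^2,\qquad
  \zeta:=\frac{\alpha\delta}{6},\qquad
  h:=140\ln W+37,\qquad
  \eta:=\frac{\alpha}{48h}.
\]

\begin{algorithm}[t]
\caption{\textsc{Improve}$(I,T)$}\label{alg:improve}
\begin{algorithmic}[1]
\If{$I$ has at most three items} \Return $T$ \EndIf
\State replace $T$ by an $\eta$-settled tree, using Lemma~\ref{lem:settle}\label{line:settle}
\State estimate $\cost(T)/E_4$ within $\pm\delta/4$
\If{the estimate is at least $3\delta/4$} \Return the tree given by Lemma~\ref{lem:dense}\label{line:dense} \EndIf
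\State split $(I,T)$ at a random triple into $(I_1,T_1),(I_2,T_2),(I_3,T_3)$
\State \Return the tree glued from \textsc{Improve}$(I_j,T_j)$, $j=1,2,3$
\end{algorithmic}
\end{algorithm}

\begin{restatable}{proposition}{improveprop}\label{prop:improve}
\textsc{Improve}$(I,T)$ returns a tree of expected cost at most $\opt(I)+\alpha\cost(T)$. The probability that some call at depth $\ell$ has four or more items is at most $W^4e^{-\ell/35}$.
\end{restatable}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with an arbitrary tree, whose cost is at most $E_4\le W^4$, and apply \textsc{Improve} repeatedly $J:=1+\lceil\log_2(DW^4)\rceil$ times. By Proposition~\ref{prop:improve}, in the idealized run the final tree $T$ satisfies
\[
  \EX[\cost(T)-\opt]\le\frac{\alpha}{1-\alpha}\opt+\alpha^JW^4\le 2\alpha\opt+\frac\alpha D .
\]
By Markov's inequality, with probability at least $19/20$ we have $\cost(T)-\opt\le40\alpha\opt+20\alpha/D$. The cost of every tree is a multiple of $1/D$. If $\opt>0$, the bound is thus at most $60\alpha\opt=\epsilon\opt$. If $\opt=0$, it is smaller than $1/D$, and so $\cost(T)=0$.

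We abort if the recursion exceeds a suitable depth $O(\log N)$, or if the subroutine of Lemma~\ref{lem:settle} exceeds its time bound. The former occurs in the idealized run with probability at most $1/40$, and the latter never does. The overall failure probability is at most $\frac1{20}+\frac1{40}+\frac1{40}=\frac1{10}$.

It remains to bound the running time. A tree with $n'$ leaves has $n'-2$ internal nodes, and a split distributes all but one of them among the three new trees. Since $n'\le2(n'-2)$ for $n'\ge4$, the calls at any one depth that have at least four items contain at most $2n$ items in total. Each depth therefore takes time $\tilde O(n)$, and so does the entire algorithm.
\end{proof}

\section{Applications}\label{sec:applications}

We first transfer Theorem~\ref{thm:main} to rooted trees and rankings, and then turn to medians. The proofs of the next two statements appear in Appendix~\ref{app:applications}.

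\paragraph{Rooted trees and rankings.}
Consider three analogues of a quartet instance, all with unit weights. In the first, we seek a rooted binary tree, and every triple has a cost for each of its three topologies. In the second, we seek a ranking with ties, and every pair has a cost for each of its three relations. In the third, we seek a ranking, and every pair has a cost for each of its two orders. In all three, the costs lie in $[0,1]$, are multiples of $1/D$, and satisfy~\eqref{eq:sep}.

\begin{restatable}{proposition}{reduceprop}\label{prop:reduce}
Each of these three problems admits a $(1+\epsilon)$-approximation that succeeds with probability at least $9/10$ and runs in time $2^{\poly(1/\epsilon)}\,n\polylog(Dn)$.
\end{restatable}

The first problem includes rooted triplet inconsistency on complete inputs, and the third includes feedback arc set in tournaments. Together with Theorem~\ref{thm:main}, this gives all the entries of Table~\ref{tab:results} other than the medians.

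\paragraph{Medians through uniform sampling.}
The following is a consequence of the main theorem of~\cite{CK25}, up to constants. Their argument is particularly short for our four metrics, and we include it for completeness.

\begin{restatable}{lemma}{samplelemma}\label{lem:sample}
Let $P$ be a multiset in one of the four metrics and let $\xi\in(0,\frac1{10})$. With probability at least $9/10$, a multiset $Q$ of $O(\xi^{-2}\log n)$ independent uniform samples from $P$ satisfies
\[
  \forall x\in\mathcal X,\qquad
  \avgcost(x,Q)\le(1+\xi)\avgopt(Q)\ \rightarrow\ \avgcost(x,P)\le(1+50\xi)\avgopt(P).
\]
\end{restatable}

\begin{proof}[Proof of Theorem~\ref{thm:median}]
Draw $Q$ as in Lemma~\ref{lem:sample} with $\xi=\epsilon/50$. Each of the four distances is a sum, over pairs, triples or quartets, of a metric on local patterns whose nonzero values are $1/2$ or $1$. Let the cost of a pattern be its average distance to the corresponding patterns in the members of $Q$. These costs are multiples of $1/(2|Q|)$, they satisfy~\eqref{eq:sep} by the triangle inequality, and the resulting objective is $\avgcost(\cdot,Q)$. After preprocessing each member of $Q$ for rank or lowest-common-ancestor queries, a cost can be evaluated in time $|Q|\polylog n$. Now apply Theorem~\ref{thm:main} or Proposition~\ref{prop:reduce} with accuracy $\xi$, and take a union bound.
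\end{proof}

\paragraph{Approximation schemes for $k$-median.}
Two known results extend this to $k$ centers. By~\cite[Corollary~1.2]{CK26}, a uniform sample of size $s=O(\epsilon^{-2})$ is, with constant probability, a stable $(\Omega(\epsilon),O(\epsilon))$-coreset in $\ell_1$, and hence in our four metrics. Given such a bound, the algorithm of~\cite{ABS10}, as formulated in~\cite[Section~5]{CK25}, computes a $(1+O(\epsilon))$-approximate $k$-median of $m$ points with constant probability. It uses $(ks/\epsilon)^{O(ks)}m$ distance evaluations and approximate $1$-median computations on $s$ points. Each of our distances can be evaluated in time $O(n\log n)$, see~\cite{BFMPS13} for trees. We can therefore make all the $1$-median computations succeed, by repeating each one and keeping its best answer.

\begin{corollary}
In each of the four metrics, $k$-median on $m$ inputs admits a randomized $(1+\epsilon)$-approximation that runs in time $2^{\poly(k/\epsilon)}\,mn\polylog(mn)$.
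\end{corollary}

\newpage
\appendix

\section{Proofs omitted from Section~\ref{sec:prelim}}

\basicfact*
\begin{proof}
The triples containing $v$ have total mass at most $w_vE_2$, which gives (a). Item (b) follows from Newton's inequalities for elementary symmetric polynomials. Item (c) holds because costs lie in $[0,1]$.

For (d), let $K$ be the total mass of the quartets on which $T$ and $S$ differ. The links $\lambda_T(v)$ and $\lambda_S(v)$ differ at $t$ exactly when $v\notin t$ and $t\cup\{v\}$ is such a quartet. The left-hand side of (d) thus equals $4K$. By~\eqref{eq:sep}, $K\le2(\cost(T)+\cost(S))$.
\end{proof}

\batchprop*
\begin{proof}
We compare the contribution of each quartet $q$ to $\cost(T')-\cost(T)$ with its contribution to the sum over $X$. Let $j=|q\cap X|$. If $j=0$, both contributions vanish. If $q\cap X=\{v\}$, then $T'$ pairs $v$ with $\lambda_T(f_v)(q\setminus\{v\})$, so the two are equal. If $j\ge2$, the first is at most $\mu(q)$ and the second is at least $-j\mu(q)$. Since $j+1\le3\binom j2$ for $j\ge2$, the total discrepancy is at most
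\[
  3\sum_q\binom{|q\cap X|}2\mu(q)\le 3\sum_{\{u,v\}\subseteq X}w_uw_vE_2\le\tfrac32\, w(X)^2E_2 .
\]
If $|X|=1$, the case $j\ge2$ does not arise.
\end{proof}

\anchorprop*
\begin{proof}
For distinct items $a,b,b'$, let $e_T(a;b,b')$ be the edge of $T$ that leaves the center of $\{a,b,b'\}$ in the direction of $a$. We claim that for every triple $s$,
\begin{equation}\label{eq:rule}
  \lambda_T\big(e_T(a;b,b')\big)(s)=
  \begin{cases}
    \lambda_T(b)(s) & \text{if }\lambda_T(b)(s)=\lambda_T(b')(s),\\
    \lambda_T(a)(s) & \text{otherwise.}
  \end{cases}
\end{equation}
Write $e=e_T(a;b,b')$, let $r$ be the center of $\{a,b,b'\}$, and let $r'$ be the center of $s$. There are three cases.
\begin{itemize}
\item If $r'=r$, then $b,b'$ lie in different branches at $r'$, and $e$ lies in the branch of $a$.
\item If $r'$ lies in the branch of $a$ at $r$, then $b,b',e$ lie in a single branch at $r'$.
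\item If $r'$ lies in the branch of $b$ at $r$, then $a,b',e$ lie in a single branch at $r'$. Hence $\lambda_T(e)(s)=\lambda_T(a)(s)=\lambda_T(b')(s)$, which agrees with both lines of~\eqref{eq:rule}. The branch of $b'$ is symmetric.
\end{itemize}
This proves~\eqref{eq:rule}. The same formula holds in $S$, and consequently
\begin{equation}\label{eq:three}
  \forall\text{ distinct } a,b,b'\in G,\qquad \norm{\lambda_T(e_T(a;b,b'))-\lambda_S(e_S(a;b,b'))}\le3\theta .
\end{equation}

We now choose $a,b,b'$ so as to describe the location of $v$. Let $t=\{x,y,z\}$ where $x=\lambda_T(v)(t)$, and root $T$ at the center $r$ of $t$. Let $T_G$ be the minimal subtree of $T$ that contains $G$. Call a maximal path of $T_G$ whose interior nodes have degree $2$ in $T_G$ a \emph{segment}. The path from $v$ to $T_G$ ends at an interior node of a segment, and this segment lies in the branch of $x$. Let $r'$ be its upper endpoint, and let $a\in G$ be a leaf at or below its lower endpoint. If $r'=r$, take $(b,b')=(y,z)$. Otherwise, take $b\in G$ in the other child subtree of $r'$, and $b'=y$.

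In both cases $e:=e_T(a;b,b')$ is the top edge of the segment. The center of a triple inside $G$ has degree $3$ in $T_G$, and no such node separates $v$ from $e$. Hence $\lambda_T(v)$ and $\lambda_T(e)$ agree on all triples inside $G$, and by Fact~\ref{fact:basic}(a) their distance is at most $w(V\setminus G)E_2$. Together with~\eqref{eq:three}, this gives the distance bound for $f:=e_S(a;b,b')$.

It remains to check that $f$ lies in the branch of $x$ at the center of $t$ in $S$. By assumption, every item of $G$ lies in the same branch in both trees. If $r'=r$, then $a$ lies in the branch of $x$ in $S$, and $f$ is the first edge of that branch. Otherwise both $a$ and $b$ lie in that branch, and $f$ is on the path between them.
\end{proof}

\section{Proofs omitted from Section~\ref{sec:framework}}\label{app:framework}

\shrinklemma*
\begin{proof}
Say that a triple $t$ \emph{decides} a quartet $q$ if every branch at the center of $t$ contains at most two items of $q$. The total volume of $I_1,I_2,I_3$ is the total mass of the quartets that the pivot does not decide. It thus suffices to show that
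\begin{equation}\label{eq:decide}
  \sum_{(q,t):\ t\text{ decides }q}\mu(q)\mu(t)\ \ge\ \frac{E_4E_3}{35}.
\end{equation}
Group all pairs $(q,t)$ by their multiset union $U$, which has seven elements and multiplicities at most $2$. A group contains at most $\binom73=35$ pairs, all with the same value of $\mu(q)\mu(t)$. We show that it contains a pair in which $t$ decides $q$.

Orient every edge of $T$ toward the side that holds at least four elements of $U$. Edges incident to leaves point away from them, so some internal node $r$ has only incoming edges. Each branch at $r$ holds at most three elements of $U$. It therefore holds at least one element, and at most one repeated item. Form $t$ by taking one item from each branch, choosing the repeated item whenever there is one. The remaining four elements are distinct, so they form a quartet $q$, and at most two of them lie in any branch. The center of $t$ is $r$, so $t$ decides $q$.

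Summing over the groups, and using $\sum_{q,t}\mu(q)\mu(t)=E_4E_3$, proves~\eqref{eq:decide}.
\end{proof}

\splitthm*
\begin{proof}
The tree $T$ is itself glued from $T_1,T_2,T_3$, so~\eqref{eq:glue} gives $\loss(t)\le C$ for every $t$. We may thus assume that $C>0$. Let $\gamma:=\sqrt{C/E_4}$. Fix an optimal tree $S$, and let $d_v:=\norm{\lambda_T(v)-\lambda_S(v)}$. By Fact~\ref{fact:basic}(d) and (b),
\begin{equation}\label{eq:degrees}
  \sum_v w_vd_v\le16C
  \qquad\text{and}\qquad
  CE_2\le\gamma^2E_3^2 .
\end{equation}

Consider the following two sets of items, the second of which depends on the pivot:
\[
  B:=\{v:\ d_v>\gamma E_3\},\qquad X:=\{v:\ \lambda_T(v)(t)\neq\lambda_S(v)(t)\}.
\]
The set $X$ consists of the items that $T$ and $S$ place in different branches, and it is disjoint from $t$. An item $v$ belongs to $X$ with probability $d_v/E_3$. Hence~\eqref{eq:degrees} yields
\begin{equation}\label{eq:sizes}
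  w(B)E_2\le\frac{16CE_2}{\gamma E_3}\le16\gamma E_3,
  \qquad
  \EX[w(X)]\le\frac{16C}{E_3},
  \qquad
  \EX[w(X)]\,E_2\le16\gamma^2E_3 .
\end{equation}
Call $t$ \emph{good} if $t\cap B=\emptyset$ and $w(X)E_2\le\gamma E_3$. The first condition fails with probability at most $16\gamma$ by Fact~\ref{fact:basic}(a), and so does the second by Markov's inequality. Pivots that are not good therefore contribute at most $32\gamma C$ to $\EX[\loss(t)]$.

Fix a good pivot $t$, and let $G:=V\setminus(B\cup X)$. Then $t\subseteq G$ and $w(V\setminus G)E_2\le17\gamma E_3$. For each $v\in X$, apply Proposition~\ref{prop:anchor} with $\theta=\gamma E_3$ twice, the second time with the roles of $T$ and $S$ exchanged. We obtain an edge $f_v$ of $S$ and an edge $e_v$ of $T$ such that $\lambda_S(f_v)(t)=\lambda_T(v)(t)$ and
\[
  \norm{\lambda_S(f_v)-\lambda_T(v)}\le20\gamma E_3,
  \qquad
  \norm{\lambda_T(e_v)-\lambda_S(v)}\le20\gamma E_3 .
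\]
Using Fact~\ref{fact:basic}(c), then that $T$ is $\eta$-settled, and then Fact~\ref{fact:basic}(c) again,
\begin{align*}
  g_v(\lambda_S(f_v))
  &\le g_v(\lambda_T(v))+20\gamma E_3\\
  &\le g_v(\lambda_T(e_v))+(20\gamma+\eta)E_3\\
  &\le g_v(\lambda_S(v))+(40\gamma+\eta)E_3 .
\end{align*}

Let $S'$ be obtained from $S$ by moving $X$ to the edges $f_v$. At the center of $t$, the tree $S'$ places every item in the same branch as $T$ does. So $S'$ is glued from trees for $I_1,I_2,I_3$. By~\eqref{eq:glue} and Proposition~\ref{prop:batch},
\[
  \loss(t)\le\cost(S')-\cost(S)
  \le w(X)\Big[(40\gamma+\eta)E_3+\tfrac32w(X)E_2\Big]
  \le w(X)\,(42\gamma+\eta)E_3 .
\]
By~\eqref{eq:sizes}, good pivots contribute at most $16(42\gamma+\eta)C$ to the expectation. Adding $32\gamma C$ completes the proof.
\end{proof}

\section{Proofs omitted from Section~\ref{sec:scheme}}\label{app:scheme}

\settlelemma*
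\begin{proof}
The algorithm works in rounds. In each round it draws $k=\tilde O(\eta^{-2})$ random triples, and uses them to estimate $g_v(\lambda_T(e))$ within $\pm\eta E_3/20$ for all items $v$ and edges $e$. This requires three queries for each item and sampled triple. The centers of the sampled triples cut $T$ into at most $2k+1$ parts, and all the edges of a part have the same estimates. We can thus find, in time $\tilde O(nk^2)$, an edge with the smallest estimate for every item.

\emph{Mark} $v$ if this edge improves on the estimate of $g_v(\lambda_T(v))$ by more than $\eta E_3/2$, and in that case denote the edge by $f_v$. For an unmarked item, let $f_v$ be the edge incident to it. Then
\begin{align}
  g_v(\lambda_T(f_v))&\le g_v(\lambda_T(v))-0.4\,\eta E_3 &&\text{for marked $v$,}\label{eq:gain}\\
  g_v(\lambda_T(f_v))&\le g_v(\lambda_T(e))+0.6\,\eta E_3 &&\text{for all $v$ and $e$.}\label{eq:nearbest}
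\end{align}
Let $\omega:=\eta E_3/(5E_2)$. Suppose that $X$ is a set of marked items that is a singleton or has weight at most $\omega$. By~\eqref{eq:gain} and Proposition~\ref{prop:batch}, moving $X$ to the edges $f_v$ lowers the cost by at least $0.1\,\eta E_3\,w(X)$.

If the marked items have total weight more than $\omega$, choose such a set with $w(X)\ge\omega/2$. It can be a single item of weight at least $\omega/2$ if there is one, and otherwise it can be built greedily. Move it and start a new round. The cost drops by at least $\eta^2E_3^2/(100E_2)\ge\eta^2E_4/100$, so there are at most $100/\eta^2$ rounds of this kind.

Otherwise, move the set $X$ of all marked items and return the resulting tree $T'$. The cost does not increase, and we claim that $T'$ is $\eta$-settled. On the triples disjoint from $X$, the link $\lambda_{T'}(v)$ agrees with $\lambda_T(f_v)$ for every item $v$. On the same triples, the link of any edge of $T'$ agrees with the link of some edge of $T$. Indeed, $T$ and $T'$ are both restrictions of the tree that contains the old and the new copies, and every edge of that tree lies on an edge of $T$ or is attached to one. The other triples have total mass at most $\omega E_2=0.2\,\eta E_3$. By~\eqref{eq:nearbest} and Fact~\ref{fact:basic}(c), no item gains more than $(0.6+0.2+0.2)\eta E_3$ from moving in $T'$.
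\end{proof}

\denselemma*
\begin{proof}
Let $\xi:=\zeta/58$, and let $M>0$ be the total weight of all items except the three heaviest. The items outside any pair or triple have weight at least $M$. Double counting thus gives $ME_3\le4E_4$ and $ME_2\le3E_3$, and so
\begin{equation}\label{eq:M}
  ME_3\le4E_4,\qquad M^2E_2\le12E_4 .
\end{equation}
An item is \emph{heavy} if it is one of the three heaviest or has weight more than $\xi M$, and it is \emph{light} otherwise. There are at most $3+1/\xi$ heavy items, and the light items have total weight at most $M$.

A \emph{skeleton} is a tree whose leaves are the heavy items and at most $2/\xi$ dummies. A \emph{labeling} $\ell$ assigns to every light item an edge of the skeleton. It defines a tree $T_\ell$, obtained by attaching each light item to its edge, in arbitrary order, and then deleting the dummies. Let $F_q(\ell):=1$ if two light items of $q$ have the same label, and $F_q(\ell):=c_q(T_\ell|_q)$ otherwise. This value depends only on the labels of the light items in $q$. Moreover, $F(\ell):=\sum_q\mu(q)F_q(\ell)$ is at least $\cost(T_\ell)$.

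\emph{A good labeling exists.}
Root an optimal tree $S$ at a heavy leaf, and process its internal nodes bottom-up. The \emph{residue} of a node is the set of light leaves below it that are not separated from it by a marked node. Mark the node if its residue has weight more than $\xi M$. Marked nodes have disjoint residues, so there are at most $1/\xi$ of them. Let $A$ consist of the heavy items and, for each marked node, one leaf from each of its two child subtrees. Every marked node has degree $3$ in the minimal subtree that contains $A$. Consider a segment of this subtree, as defined in the proof of Proposition~\ref{prop:anchor}. The leaves outside $A$ that hang from the segment all belong to the residue of its highest interior node. This node is unmarked, so they have weight at most $\xi M$.

Take as the skeleton the restriction of $S$ to $A$, regarding its light leaves as dummies. Its edges are the segments. Let $\ell^0$ label each item outside $A$ by the segment from which it hangs, and each light item of $A$ by the edge incident to its dummy. Every label is used by items of total weight at most $2\xi M$. Hence the quartets with a repeated label have total mass at most $\frac12\cdot2\xi M\cdot M\cdot E_2\le12\xi E_4$. Every other quartet has the same topology in $T_{\ell^0}$ as in $S$. Thus $F(\ell^0)\le\opt+12\xi E_4$.

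\emph{The algorithm.}
Partition the light items into groups $L_1,\dots,L_J$, each of weight at most $2\xi M$, with $J\le1+1/\xi$. For each $j$, independently draw a sample of $k=O(\xi^{-2}\log(1/\xi))$ random triples. For a light item $v$, a label $a$ and a labeling $\ell$, define
\[
  F_v(a,\ell):=\sum_{t\not\ni v}\mu(t)\,F_{t\cup\{v\}}(\ell\text{ with $v$ relabeled to $a$}).
\]
A \emph{guess} for group $j$ assigns labels to the light items in the $j$-th sample. Given a guess, we compute the empirical value of $F_v(a,\cdot)$ on the $j$-th sample, and give each $v\in L_j$ a label $a$ that minimizes it. We try all skeletons and all combinations of one guess per group, which yields $2^{\poly(1/\xi)}$ candidate trees. We then estimate the cost of each candidate within $\pm\xi E_4$, by sampling quartets, and return the best one. The running time is as claimed.

\emph{Analysis.}
Consider the skeleton of $\ell^0$. For $j=1,\dots,J$, let $\ell^j$ be obtained from $\ell^{j-1}$ by relabeling $L_j$ as the algorithm does under the guess that agrees with $\ell^{j-1}$. Then $T_{\ell^J}$ is one of the candidates. The labeling $\ell^{j-1}$ is independent of the $j$-th sample, and there are $O(1/\xi)$ labels. By Hoeffding's inequality, for each $v\in L_j$, the largest error among the empirical values of $F_v(a,\ell^{j-1})$ has expectation at most $\xi E_3$. So the new label of $v$ is worse than its old one by at most $2\xi E_3$ in expectation. The counting in the proof of Proposition~\ref{prop:batch} applies verbatim to $F$, and gives
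\[
  \EX[F(\ell^j)]\le\EX[F(\ell^{j-1})]+2\xi E_3\,w(L_j)+\tfrac32w(L_j)^2E_2 .
\]
Summing over $j$ and using~\eqref{eq:M}, the total increase is at most $2\xi ME_3+3\xi M^2E_2\le44\xi E_4$. The final selection loses at most $2\xi E_4$. The expected cost is thus at most $\opt+(12+44+2)\xi E_4=\opt+\zeta E_4$.
\end{proof}

\improveprop*
\begin{proof}
Let $C:=\cost(T)$. Calls with at most three items are solved optimally, and we ignore them. For any other call $\nu$, let $U_\nu$ be the volume of its instance, let $C_\nu$ be the cost of its tree after line~\ref{line:settle}, and let $\rho_\nu:=C_\nu/U_\nu$. A call that returns in line~\ref{line:dense} is \emph{dense} and has $\rho_\nu\ge\delta/2$. The remaining calls \emph{split} and have $\rho_\nu\le\delta$. We use two properties of the recursion tree.
\begin{enumerate}
\item[(i)] By~\eqref{eq:glue} and Lemma~\ref{lem:settle}, the values $C_\nu$ of the children of a call sum to at most its own value. Hence $\sum_\nu C_\nu\le C$ over any set of calls none of which is an ancestor of another.
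\item[(ii)] Condition on everything that precedes the choice of the pivot in a call $\nu$. By Lemma~\ref{lem:shrink}, the calls $\ell$ levels below $\nu$ have expected total volume at most $(34/35)^\ell U_\nu$. Hence $\nu$ and all its descendants have expected total volume at most $35U_\nu$.
\end{enumerate}
Every call under consideration has volume at least $1$, and the root has volume at most $W^4$. So (ii) and Markov's inequality give the second assertion. The expected number of nonempty levels is thus at most $\sum_{\ell\ge0}\min\{1,W^4e^{-\ell/35}\}\le h$.

By~\eqref{eq:glue}, the cost of the output exceeds $\opt(I)$ by the sum of the losses of the calls that split, plus the sum of the errors of the dense calls. Applying Theorem~\ref{thm:split} or Lemma~\ref{lem:dense} to each call, conditioned on its history, bounds the expected excess by
\begin{equation}\label{eq:total}
  704\,\EX\Big[\sum_{\nu\text{ splits}}C_\nu\sqrt{\rho_\nu}\Big]
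  +16\eta\,\EX\Big[\sum_{\nu\text{ splits}}C_\nu\Big]
  +\zeta\,\EX\Big[\sum_{\nu\text{ dense}}U_\nu\Big].
\end{equation}
Applying (i) to each level, the second term is at most $16\eta hC=\alpha C/3$. Dense calls have no children and satisfy $U_\nu\le2C_\nu/\delta$, so by (i) the third term is at most $2\zeta C/\delta=\alpha C/3$.

For the first term, let class $i\ge0$ consist of the calls that split and have $4^{-i-1}\delta<\rho_\nu\le4^{-i}\delta$. Calls with $\rho_\nu=0$ contribute nothing. Consider the calls of class $i$ that have no proper ancestor in class $i$. By (i), their total volume is at most $4^{i+1}C/\delta$. Whether a call is among them is determined before its pivot is drawn. So by (ii), the entire class has expected total volume at most $35\cdot4^{i+1}C/\delta$. Since $C_\nu\sqrt{\rho_\nu}=U_\nu\rho_\nu^{3/2}$,
\[
  \EX\Big[\sum_{\nu\text{ in class }i}C_\nu\sqrt{\rho_\nu}\Big]
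  \le(4^{-i}\delta)^{3/2}\cdot\frac{35\cdot4^{i+1}C}{\delta}
  =140\cdot2^{-i}\sqrt\delta\,C .
\]
Summing over $i$, the first term of~\eqref{eq:total} is at most $704\cdot280\sqrt\delta\,C\le\alpha C/3$.
\end{proof}

\section{Proofs omitted from Section~\ref{sec:applications}}\label{app:applications}

\reduceprop*
\begin{proof}
Let $H:=Dn^4$, and denote the objective of the given problem by $\cost'$ and its optimum by $\opt'$.

For rooted trees, add one item $a$ of weight $H$. Deleting $a$ and rooting at its neighbor is a bijection between trees on $V\cup\{a\}$ and rooted binary trees on $V$. The topology $uv|xa$ corresponds to the rooted topology in which $u,v$ are siblings, and we give it the same cost.

For rankings with ties, add two items $a,b$ of weight $H$. A tree on $V\cup\{a,b\}$ orders the items by the node at which they branch off the path from $a$ to $b$, and every ranking with ties arises in this way. The topologies $au|vb$, $av|ub$ and $ab|uv$ correspond to $u$ preceding $v$, to $v$ preceding $u$, and to a tie, and we give them the same costs. For rankings without ties, do the same and let every tie cost $1$. Breaking ties arbitrarily then does not increase the cost.

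In each case, a quartet that does not contain all the new items gets cost $1$ for all three topologies. Condition~\eqref{eq:sep} holds, and the total weight is at most $n+2H$. If $j\in\{1,2\}$ items were added, then
\[
  \cost(T)=H^j\cost'(T)+\kappa_0,
\]
where $\kappa_0\le n^4H^{j-1}=H^j/D$ does not depend on $T$. Theorem~\ref{thm:main} with accuracy $\epsilon/2$ thus returns a solution with $\cost'\le(1+\epsilon/2)\opt'+\epsilon/(2D)$. All values of $\cost'$ are multiples of $1/D$. So this is at most $(1+\epsilon)\opt'$ if $\opt'>0$, and it forces $\cost'=0$ otherwise.
\end{proof}

\samplelemma*
\begin{proof}
Let $x^*$ be a $1$-median of $P$. For a pair, triple or quartet $s$ and a pattern $\tau$ on $s$, consider the average distance from $\tau$ to the patterns that the inputs induce on $s$. There are $O(n^4)$ such averages. By Hoeffding's inequality, with probability at least $19/20$, each of them changes by at most $\xi$ when $P$ is replaced by $Q$. By Markov's inequality, with probability at least $19/20$ we have $\avgcost(x^*,Q)\le20\avgopt(P)$. Assume that both events occur, and let $x$ satisfy $\avgcost(x,Q)\le(1+\xi)\avgopt(Q)$.

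The difference between the costs of $x$ and $x^*$ involves only the sets $s$ on which their patterns differ, and there are at most $2\dist(x,x^*)$ such sets. Hence
\begin{align*}
  \avgcost(x,P)-\avgopt(P)
  &\le\avgcost(x,Q)-\avgcost(x^*,Q)+4\xi\dist(x,x^*)\\
  &\le20\xi\avgopt(P)+4\xi\big(\avgcost(x,P)+\avgopt(P)\big),
\end{align*}
where the second line uses $\avgopt(Q)\le\avgcost(x^*,Q)$ and the triangle inequality. Rearranging gives $\avgcost(x,P)\le\frac{1+24\xi}{1-4\xi}\avgopt(P)\le(1+50\xi)\avgopt(P)$.
\end{proof}

\end{document}
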